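# Graph characteristic classes of manifold bundles in all loop orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** The homology of the Lie graph complex gives rational characteristic classes of fibrations whose fiber is a Poincaré complex. Naef–Stoll raised the problem of finding the relations that these classes satisfy on fiber bundles, and solved it for graphs with one loop. We solve it in every loop order. For an oriented bundle of closed topological manifolds, of any dimension and with any fundamental group, all classes of non-trivalent graphs vanish, while trivalent graphs give Miller–Morita–Mumford classes. As an application, we find all stable relations between the graph classes on the classifying space of diffeomorphisms of $\#^g S^m\times S^m$ relative to a disk.

## 1 Introduction

The Lie graph complex $\mathrm{GC}^d(n,s)$ is spanned by connected graphs with $n$ loops and $s$ numbered hairs. The vertices have valence at least three and are labeled by the generating operations of a $C_\infty$-algebra. The differential splits a vertex in two, so it lowers the *excess*
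$$j=\sum_v(\operatorname{val}(v)-3)$$
by one. The parameter $d$ affects only degrees and signs. For even $d$ and $s=0$ or $1$, the homology in excess $j$ is $H_j(\mathrm{Out}(F_n);\mathbb Q)$ or $H_j(\mathrm{Aut}(F_n);\mathbb Q)$, respectively [Kon, CKV].

Let $p\colon E\to B$ be an oriented fibration whose fiber is a simply connected Poincaré complex of dimension $d$. The cochains of $E$ are modeled by a Frobenius $C_\infty$-algebra over the cochains of $B$. Contracting its structure tensors along graphs gives characteristic classes
$$\kappa(\gamma;x_1,\dots,x_s)\in H^*(B;\mathbb Q),\qquad \gamma\in H(\mathrm{GC}^d(n,s)),\quad x_i\in H^*(E;\mathbb Q).$$
This construction is due to Berglund [Ber] and is described in [NS, §6.4]. It has precursors in work of Kontsevich [Kon] and Matsuyuki [Mat].

The classes are far from trivial. By work of Berglund–Madsen [BM], they account for most of the stable cohomology of the self-equivalences and block diffeomorphisms of highly connected manifolds. The stable cohomology of the diffeomorphism groups is much smaller. This led Naef–Stoll [NS, §1.2.1] to the problem of identifying the relations that hold on fiber bundles.

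### 1.1 Main result

We compute all graph classes of all oriented bundles of closed manifolds. Write $e\in H^d(E;\mathbb Q)$ for the Euler class of the vertical tangent microbundle.

**Theorem A** (see Theorem 5.4). *Let $p\colon E\to B$ be an oriented fiber bundle whose fiber is a closed connected topological manifold of dimension $d\geq1$. Let $\gamma\in H(\mathrm{GC}^d(n,s))$ and $x_1,\dots,x_s\in H^*(E;\mathbb Q)$.*

1. *If $\gamma$ has positive excess, then $\kappa(\gamma;x_1,\dots,x_s)=0$.*
2. *If $\gamma$ is the class of a trivalent graph, then $\kappa(\gamma;x_1,\dots,x_s)=\pm\,p_!(e^nx_1\cdots x_s)$.*

The substance of the theorem is part (1). We prove it in a stronger form: the class that $\gamma$ defines on the $s$-fold fiber product $E\times_B\dots\times_BE$ already vanishes. For odd $d$ we have $e=0$, so every class with at least one loop vanishes.

The fiber need not be simply connected, since we construct the required models for all manifold bundles. We work over finite complexes $B$. These detect rational cohomology, so the theorem holds over any base for which Berglund's classes are defined (see Remark 3.7).

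**Earlier work.** Naef–Stoll [NS, §6.4] proved part (1) for $n=1$ and simply connected fibers. They combined a rational model of the fiberwise THH transfer with the index theorem of Dwyer–Weiss–Williams [DWW]. They also deduced vanishing for classes assembled from pieces that include a one-loop class of positive excess. This does not reach all classes: Grego–Vítek–Willwacher [GVW] showed that assembled classes fail to generate the homology, even below the virtual cohomological dimension.

The theorem of Naef–Stoll is formulated for directed graphs and also allows fibers with boundary, a case we do not treat. There is also a construction of graph classes with general coefficients, due to Barkan–Steinebrunner and Bianchi (see [Bia]). We use only Berglund's rational definition.

**The proof.** We use neither K-theory nor any knowledge of graph homology. There are three steps.

1. The cochains of a manifold bundle carry a Frobenius $C_\infty$-structure whose tensors are supported arbitrarily close to the diagonals. It is unique up to homotopy, and so is its germ along any closed subset of $E$.
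2. This structure has the same graph classes as every Frobenius model of the bundle. The graph classes are therefore both local and homotopy invariant.
3. A section of $E$ has a neighborhood that is an $\mathbb R^d$-bundle. By locality, we may replace $E$ by the fiberwise one-point compactification of this neighborhood. This is a sphere bundle, and it has a model without higher operations. On that model every non-trivalent graph evaluates to zero.

This treats graphs with hairs. Graphs without hairs are then handled by a derivation that adds a hair.

**Relation to homotopy Frobenius structures.** Using locality to make higher operations canonical goes back to Sullivan's appendix to [TZ]. Our first step adapts the quasilocal operations of Johnson-Freyd [JF] to families of topological manifolds; see also Campos–Merkulov–Willwacher [CMW]. The second step uses a version over a base of two results of Hamilton–Lazarev: the uniqueness of cyclic $C_\infty$-structures [HL1] and the invariance of their graph classes [HL2]. We prove the version we need.

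Naef–Willwacher [NW] recently constructed homotopy Frobenius structures in all genera for parallelized manifolds. Our argument needs only genus zero, and hence no tangential structure.

### 1.2 Applications

Let $d=2m\ge6$, and let $W_{g,1}$ be $\#^gS^m\times S^m$ with an open disk removed. Let $\Pi$ be the graded vector space with basis the Pontryagin classes $p_i$ for $i>m/4$. Let $\Lambda$ be the free graded commutative algebra on
$$\bigoplus_{n,s}H(\mathrm{GC}^d(n,s))\otimes_{\Sigma_s}\Pi^{\otimes s}.$$
By [BM], the stable rational cohomology of the block diffeomorphisms of $W_{g,1}$ is obtained from $\Lambda$ by freely adjoining the Borel classes and one class for each product $p_ip_j$. The generators of $\Lambda$ are realized by Berglund's construction (see [NS, §1.2.1]). Write $\langle n;i_1,\dots,i_s\rangle\in\Lambda$ for the class of a trivalent graph with $n$ loops and hairs labeled $p_{i_1},\dots,p_{i_s}$.

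**Corollary B** (see Corollary 6.1). *The kernel of $\kappa\colon\Lambda\to\lim_gH^*(\mathrm{BDiff}_\partial(W_{g,1});\mathbb Q)$ is the ideal generated by*

1. *the classes of positive excess,*
2. *the classes $\langle n;i_1,\dots,i_s\rangle$ with some $i_r>m$,*
3. *the differences $\langle n;m,i_2,\dots,i_s\rangle-\langle n+2;i_2,\dots,i_s\rangle$.*

Relations (2) and (3) already hold in $H^*(\mathrm{BSO}(2m);\mathbb Q)$, so Theorem A supplies every other relation. For example, the dimension of $H_*(\mathrm{Out}(F_n);\mathbb Q)$ grows faster than exponentially by Borinsky–Vogtmann [BV], but only $H_0$ survives on fiber bundles.

## 2 Preliminaries

This section sets up the cochain models and the operadic language used later.

### 2.1 Manifold bundles

**Convention 2.1.** Coefficients are rational, differentials have degree $1$, and $d\ge1$ is fixed. We write $X[t,dt]$ for the tensor product of $X$ with the polynomial forms on an interval, and $x|_0$, $x|_1$ for the two evaluations.

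From now on $B$ is a connected finite simplicial complex. A *manifold bundle* is an oriented fiber bundle $p\colon E\to B$ whose fiber $M$ is a closed connected topological $d$-manifold. Its total space is a compact Euclidean neighborhood retract (ENR). We write $E^s$ for the $s$-fold fiber product over $B$ and $\Delta\colon E\to E^s$ for the diagonal. The Euler class is $e=\Delta^*\Delta_!(1)$, taken with $s=2$.

We use the Kister–Mazur theorem in the following form [Kis, Hol].

**Proposition 2.2.** *Let $Y\to X$ be a fiber bundle over a compact ENR whose fiber is an $N$-manifold without boundary, and let $\sigma$ be a section. Every neighborhood of $\sigma(X)$ contains an open neighborhood that is an $\mathbb R^N$-bundle over $X$ with zero section $\sigma$.*

### 2.2 Sheaves of forms

For a metrizable locally contractible space $X$, let $\Omega_X$ be the sheafification of $U\mapsto A_{\mathrm{PL}}(\operatorname{Sing}U)$. It is a sheaf of cdgas that resolves $\mathbb Q$.

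Polynomial forms extend from simplicial subsets. Hence the presheaf has surjective restriction maps, and compatible local sections can be glued. By paracompactness $\Omega_X$ is flabby [Bre, §I.6]. Flabby sheaves of vector spaces are injective [KS, Exercise II.10]. They are also soft, and so is every module over a soft sheaf of rings.

Put $k=\Omega_B$. A *$k$-module* is a bounded below sheaf of dg modules over $k$, and quasi-isomorphisms are tested on stalks. By softness, the global sections functor $\Gamma$ is exact and preserves quasi-isomorphisms. Tensor powers over $k$ preserve quasi-isomorphisms between modules with semifree stalks.

A $k$-module $R$ is *finite* if it is locally semifree of finite rank. In that case $\operatorname{Hom}(R,X)=\Gamma(R^\vee\otimes_kX)$ preserves quasi-isomorphisms in $X$. A *pairing* on $X$ is a graded symmetric chain map $X\otimes_kX\to k$ of degree $-d$. A pairing on a finite module is *perfect* if its adjoint is an isomorphism.

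**Construction 2.3.** Let $p$ be a manifold bundle and put $V=p_*\Omega_E$. Since $k$ is a bounded below complex of injective sheaves, fiber integration is represented by a $\mathbb Q$-linear chain map $\int\colon V\to k$ of degree $-d$, unique up to homotopy. Choose one, and extend it $k$-linearly to the cdga
$$A=k\otimes_{\mathbb Q}V.$$
Then $A$ has semifree stalks and carries the pairing $b(a,a')=\int aa'$. We put $P(s)=\Gamma(A^{\otimes_ks})$.

**Lemma 2.4.** *Let $q\colon E^s\to B$ be the projection, and put $\mathcal P_s=q^{-1}k\otimes\bigotimes_i\mathrm{pr}_i^{-1}\Omega_E$.*

1. *$\mathcal P_s$ is a soft resolution of $\mathbb Q$ with global sections $P(s)$. In particular $H(P(s))=H^*(E^s)$.*
2. *Multiplying two tensor factors is induced by a map of sheaves $\iota^{-1}\mathcal P_s\to\mathcal P_{s-1}$, where $\iota$ is the corresponding partial diagonal.*
3. *Applying $\int$ to one factor is induced by a map of sheaves $\mathrm{pr}_*\mathcal P_s\to\mathcal P_{s-1}$. It represents integration along the corresponding projection $\mathrm{pr}\colon E^s\to E^{s-1}$.*

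*Proof.* The Künneth formula on stalks shows that $\mathcal P_s$ is a resolution. Products of partitions of unity on the factors give arbitrarily fine partitions of unity in the ring $\mathcal P_s^0$, so $\mathcal P_s$ is soft. Proper base change and the projection formula [KS, §2.5] give $\mathrm{pr}_*\mathcal P_s\cong\mathcal P_{s-1}\otimes q^{-1}V$. Iterating this proves (1). It also proves (3), because fiber integration commutes with base change. Part (2) holds by construction. ∎

In particular, elements of $P(s)$ have supports in $E^s$.

### 2.3 Modular operads and the Lie graph complex

A *$d$-modular operad* $Q$ consists of complexes $Q(s)$ with $\Sigma_s$-actions and gluing maps
$$Q(s)\otimes Q(s')\to Q(s+s'-2),\qquad Q(s)\to Q(s-2).$$
These have degree $-d$, are symmetric in the two glued slots, and commute with each other up to the Koszul sign. This is a twisted modular operad in the sense of [GK], without units or genus grading. A *$d$-cyclic operad* has only the first kind of gluing, and we consider it in arities $s\ge3$.

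A $k$-module $X$ with a pairing gives the $d$-modular operad $\mathrm{End}_X(s)=\Gamma(X^{\otimes_ks})$. This is functorial in isometric chain maps, and the pairing need not be perfect. For example, $P=\mathrm{End}_A$.

For a Poincaré duality algebra $H$ of dimension $d$, let $\delta_s\in H^{\otimes s}$ be the tensor whose contraction in the last $s-1$ slots is the iterated product. It has degree $d(s-1)$. The $\delta_s$ span a $d$-cyclic operad $\mathrm{Com}_d$, which does not depend on $H$.

The *untwisting* $\overline Q(s)=Q(s)\otimes(\mathbb Q\delta_s)^{-1}$ is an equivalence from $d$-cyclic operads to ordinary non-unital cyclic operads. Regarding the first slot as the output, contraction maps $\overline{\mathrm{End}}_X$ to the usual endomorphism operad of $X$. This convention fixes all signs below.

**Definition 2.5.** Let $\mathcal C_d$ be the $d$-cyclic operad whose untwisting is $C_\infty$, the minimal resolution of the cyclic commutative operad. The *Lie graph complex* $\mathrm{GC}^d$ is the $d$-modular envelope of $\mathcal C_d$. We write $\mathrm{GC}^d(n,s)$ for its part of loop order $n$ and arity $s$.

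The generators of $C_\infty$ with $s\geq3$ slots have degree $3-s$. So a graph of excess $j$ in $\mathrm{GC}^d(n,s)$ has degree $d(n-1+s)-j$. Up to the shift of the hairs by $d$, this is the complex of [NS, §6.4].

Any map $m\colon\mathcal C_d\to Q$ to a $d$-modular operad extends to graphs, and we write $m(\gamma)$ for its value on $\gamma$. If $\gamma$ has hairs, this only requires $Q$ to be defined in arities $s\ge1$.

A *homotopy* is a map $\mathcal C_d\to Q[t,dt]$. Homotopies also extend to graphs, so homotopic maps agree on graph homology. Since $\mathcal C_d$ is cofibrant, maps out of it lift along quasi-isomorphisms up to homotopy, and the lift is unique up to homotopy.

**Lemma 2.6.** *Let $Q$ be a $d$-cyclic operad with $H^i(Q(s))=0$ for $i<d(s-1)$.*

1. *Every map $\mathrm{Com}_d\to H(Q)$ is induced by a map $m\colon\mathcal C_d\to Q$, which is unique up to homotopy.*
2. *If two closed derivations $\mathcal C_d\to Q$ along $m$ of degree $0$ agree on cohomology, then their difference is the boundary of a derivation.*

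*Proof.* We untwist. Since $C_\infty$ lies in degrees $\le0$, every chain map from it to $\overline Q$ lands in the truncation $\tau_{\le0}\overline Q$. By hypothesis, $\tau_{\le0}\overline Q\to H^0(\overline Q)$ is a surjective quasi-isomorphism. This proves (1).

In (2), the difference takes values in the kernel of this map, which is an acyclic ideal. A bounding derivation is constructed on generators, by induction on the arity. ∎

## 3 $C_\infty$-preliminaries

In this section we show that graph classes depend only on the underlying $C_\infty$-structure and the pairing. We then define the classes of a manifold bundle.

### 3.1 Maps of $C_\infty$-algebras

All $C_\infty$-algebras are over $k$, and maps between them are $\infty$-morphisms $f=(f_1,f_2,\dots)$; see [LV]. An *isotopy* is a map with $f_1=\mathrm{id}$. We recall two standard facts.

**Lemma 3.1.**

1. *Let $f\colon X\to Y$ be a quasi-isomorphism of $C_\infty$-algebras, and let $f'\colon R\to Y$ be a map with $R$ finite. Every chain map $\phi_1\colon R\to X$ with $f_1\phi_1\simeq f_1'$ extends to a map of $C_\infty$-algebras.*
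2. *Homotopic maps $\mathcal C_d\to\mathrm{End}_X$ define isotopic $C_\infty$-structures on $X$.*

*Proof.* Maps $R\to X$ are the Maurer–Cartan elements of a convolution $L_\infty$-algebra, which is complete for the filtration by arity. Since $R$ is finite, $f$ induces a quasi-isomorphism on its graded pieces. By the Goldman–Millson theorem [DR], it therefore induces a bijection on gauge classes. A preimage of $f'$ has linear part homotopic to $\phi_1$, and a gauge transformation makes it equal to $\phi_1$. This proves (1).

A homotopy as in (2) gives a polynomial family of codifferentials $\partial_t$ on the bar construction. It also gives coderivations $\lambda_t$ without linear part, such that $\dot\partial_t=[\lambda_t,\partial_t]$. The equation $\dot\phi_t=\lambda_t\phi_t$ with $\phi_0=\mathrm{id}$ can be solved arity by arity. Its solution at $t=1$ is the isotopy. ∎

### 3.2 Frobenius $C_\infty$-algebras

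**Definition 3.2.** Let $R$ be a finite $k$-module with a perfect pairing $b_R$. A *Frobenius structure* on $(R,b_R)$ is a map $\mu\colon\mathcal C_d\to\mathrm{End}_R$. Equivalently, it is a $C_\infty$-structure $(\mu_2,\mu_3,\dots)$ for which the forms $b_R(\mu_r(-,\dots,-),-)$ are cyclically invariant. A *homotopy unit* is a cocycle $1\in\Gamma R$ of degree $0$ with $\mu_2(1,-)\simeq\mathrm{id}$.

**Proposition 3.3.** *Let $\mu$ and $\mu'$ be Frobenius structures on $(R,b_R)$ that are isotopic as $C_\infty$-structures. Assume that $\mu$ has a homotopy unit. Then $\mu(\gamma)$ and $\mu'(\gamma)$ are cohomologous for every cocycle $\gamma\in\mathrm{GC}^d$.*

*Proof.* Let $W=(R[1])^\vee$, and let $L=\prod_{r\ge1}L^r$ be the global sections of the complete free Lie algebra on $W$ over $k$. Here $r$ denotes word length. The two structures correspond to differentials $\partial$ and $\partial'$ on this Lie algebra. The isotopy gives an automorphism $\phi$ with linear part the identity and $\phi\partial'=\partial\phi$.

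The pairing is an element $\omega\in L^2$, and cyclic invariance says that $\partial\omega=0=\partial'\omega$. Hence
$$\alpha=\phi(\omega)-\omega\in L^{\ge3}$$
is a cocycle for $\partial$.

*Step 1: $(L,\partial)$ is acyclic.* By the Poincaré–Birkhoff–Witt theorem, it is a direct summand of the dual bar complex $\prod_{r\ge1}\Gamma(W^{\otimes r})$. On this complex, let $h$ insert $1$ as the first argument. The commutator $[\partial,h]$ preserves the complete filtration by word length. On the graded pieces it is, up to sign, precomposition with $\mu_2(1,-)\otimes\mathrm{id}$. So $[\partial,h]$ is a null-homotopic quasi-isomorphism, and the complex is acyclic.

*Step 2: $\alpha=\partial x$ for some $x\in L^{\ge2}$.* By Step 1 we have $\alpha=\partial y$ for some $y=y_1+y_2+\cdots$. In word lengths one and two, this says that $y_1$ is closed and that $y_1\circ\mu_2$ is exact. Inserting $1$ shows that $y_1$ is the differential of some $z\in\Gamma W$. Take $x=y-\partial z$.

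*Step 3: interpolation.* We extend scalars to $k[t,dt]$ in each word length and write $D$ for the total differential induced by $\partial$. The element
$$\Theta=\omega+D(tx)=\omega+t\alpha+dt\cdot x$$
is closed, with $\Theta|_0=\omega$ and $\Theta|_1=\phi(\omega)$. Its quadratic part $\widetilde\omega=\omega+dt\cdot x_2$ is a perfect pairing, since $dt$ is nilpotent.

We construct an automorphism $\Phi$ with linear part the identity such that
$$\Phi(\widetilde\omega)=\Theta,\qquad\Phi|_0=\mathrm{id},\qquad\Phi|_1=\phi.$$
Start with $(1-t)\,\mathrm{id}+t\phi$ on generators. The error $\Theta-\Phi(\widetilde\omega)$ has word length at least three and vanishes at both ends.

Suppose that the error starts in word length $r+1$. Adding a term $\theta$ of word length $r$ to $\Phi$ on generators changes $\Phi(\widetilde\omega)$ by $\theta(\widetilde\omega)$, modulo longer words. Here $\theta$ acts as a derivation. Since $\widetilde\omega$ is perfect, the map $\theta\mapsto\theta(\widetilde\omega)$ is identified with the bracket $W\otimes\mathrm{Lie}^r(W)\to\mathrm{Lie}^{r+1}(W)$. In characteristic zero, this bracket has a natural linear section. So we can remove the leading error by a term $\theta$ that vanishes at both ends. Iterating gives $\Phi$.

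The differential $\Phi^{-1}D\Phi$ annihilates $\widetilde\omega$. It is therefore a Frobenius structure on $(R[t,dt],\widetilde\omega)$ over $k[t,dt]$, and its ends are $\mu$ and $\mu'$. Its value on $\gamma$ is a cocycle of $\Gamma(R^{\otimes_ks})[t,dt]$ with ends $\mu(\gamma)$ and $\mu'(\gamma)$. ∎

### 3.3 Frobenius models and graph classes

**Definition 3.4.** A *Frobenius model* of a manifold bundle consists of $(R,b_R,\mu)$ as in Definition 3.2 and a quasi-isomorphism of $C_\infty$-algebras $f\colon R\to A$. We require that $f_1$ identifies $b_R$ with the Poincaré pairing on the cohomology of each fiber.

**Lemma 3.5.** *A Frobenius model has a homotopy unit, and $b_R-f_1^*b$ is the coboundary of a symmetric form.*

*Proof.* Choose a cocycle $1\in\Gamma R$ with $f_1(1)$ cohomologous to the unit of $A$. Then $f_1\circ\mu_2(1,-)\simeq f_1$. Since $\operatorname{Hom}(R,R)\to\operatorname{Hom}(R,A)$ is a quasi-isomorphism, $1$ is a homotopy unit.

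Cyclic invariance now gives $b_R\simeq b_R(1,-)\circ\mu_2$, and $f_2$ gives $f_1^*b\simeq(\int f_1)\circ\mu_2$. The cohomology sheaves of $R^\vee$ lie in degrees $\ge-d$, so a class in $H^{-d}(\Gamma R^\vee)$ is determined on the fibers. There $b_R(1,-)$ and $\int f_1$ agree. Hence $b_R-f_1^*b$ is a coboundary, and we may symmetrize a primitive. ∎

**Definition 3.6.** For $\gamma\in H(\mathrm{GC}^d(n,s))$ of excess $j$, the *graph class* of a Frobenius model is
$$Z(\gamma)=[f_1^{\otimes s}\mu(\gamma)]\in H^{d(n-1+s)-j}(E^s).$$
We define $\kappa(\gamma;x_1,\dots,x_s)\in H^*(B)$ as the fiber integral of $Z(\gamma)\cdot(x_1\times\dots\times x_s)$.

By Lemma 3.5, the class $\kappa(\gamma;x_1,\dots,x_s)$ is also obtained by contracting $\mu(\gamma)$ with representatives of the $x_i$ in $\Gamma R$. Frobenius models pull back along maps $B'\to B$ by extension of scalars, and the graph classes are natural for this operation.

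**Remark 3.7.** These are Berglund's classes. His construction uses a group $G$, an equivariant cdga model $k'\to S$ of $p$, and an equivariant quasi-isomorphism $R'\to S$ from a finite semifree Frobenius $C_\infty$-algebra over $k'$; see [NS, §§5.1, 6.4].

The cdgas $k'$ and $S$ map compatibly and equivariantly to the forms on the $G$-coverings $\widetilde B$ and $\widetilde E$. Thus $\Omega_{\widetilde B}\otimes_{k'}R'$ descends to a finite Frobenius $C_\infty$-algebra over $k$ with a quasi-isomorphism to $V$. Applying Lemma 3.1(1) to the multiplication $A\to V$ turns it into a Frobenius model. Evaluation of graphs commutes with extension of scalars, so the two sets of classes agree. For an infinite base, the same applies after pulling back to any finite complex.

## 4 Local operations

In this section we construct the local Frobenius structure of a manifold bundle. We then show that it computes the graph classes of every Frobenius model.

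### 4.1 Definition and cohomology

Let $\operatorname{Tel}P(s)$ be the complex of sequences $x=(x_i)_{i\ge0}$ with $x_i\in P(s)[t,dt]$ and $x_i|_1=x_{i+1}|_0$. These complexes form a $d$-modular operad. The evaluation $\mathrm{ev}(x)=x_0|_0$ is a quasi-isomorphism to $P$.

**Definition 4.1.** Let $O\subseteq E$ be open and $s\ge1$. We define $\mathrm{Loc}_O(s)\subseteq\operatorname{Tel}P(s)$ to consist of the sequences whose supports converge to $\Delta(K)$ for some compact $K\subseteq O$. This means that every neighborhood of $\Delta(K)$ contains $\operatorname{supp}x_i$ for almost all $i$. We put $\mathrm{Loc}=\mathrm{Loc}_E$ and $\mathrm{Loc}(0)=\operatorname{Tel}P(0)$.

By Lemma 2.4, every point in the support of a glued element arises from the original supports as follows: take a point whose two glued coordinates agree, and delete those coordinates. Hence $\mathrm{Loc}$ is a $d$-modular operad, and $\mathrm{Loc}_O$ is an ideal in arities $s\ge1$. For a closed subset $C\subseteq E$ we obtain the operad of *germs along $C$*,
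$$\mathrm{Loc}|_C=\mathrm{Loc}/\mathrm{Loc}_{E\setminus C}\qquad(s\ge1).$$

Let $\pi$ be the map from arity $s$ to arity $1$ that glues the constant sequence $1\in\mathrm{Loc}(1)$ into the last $s-1$ slots. It has degree $-d(s-1)$ and integrates along $\mathrm{pr}_1\colon E^s\to E$. After untwisting, it evaluates an operation on $(1,\dots,1)$.

**Lemma 4.2.** *For $s\ge1$, the map $\pi$ induces isomorphisms*
$$H^i(\mathrm{Loc}(s))\cong H^{i-d(s-1)}(E),\qquad H^i(\mathrm{Loc}|_C(s))\cong H^{i-d(s-1)}(C).$$
*The first is $(\mathrm{pr}_1)_!\circ\mathrm{ev}$. The quotient map corresponds to restriction from $E$ to $C$.*

*Proof.* We claim that for every open $O$, both maps in
$$\mathrm{Loc}_O(s)\xrightarrow{\ \pi\ }\mathrm{Loc}_O(1)\longleftarrow\Gamma_c(O;\mathcal P_1)$$
are quasi-isomorphisms, where the second includes the constant sequences. By softness, $P(1)/\Gamma_c(E\setminus C;\mathcal P_1)=\Gamma(C;\mathcal P_1)$. So the lemma follows from the claim for $O=E$ and $O=E\setminus C$.

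By Proposition 2.2, the diagonal in $E^s$ has a basis of open neighborhoods $W_1\supseteq W_2\supseteq\cdots$ that are $\mathbb R^{d(s-1)}$-bundles over $E$ via $\mathrm{pr}_1$. For an open set $O'$ with compact closure in $O$, put
$$X_0=P(s),\qquad X_r=\Gamma_c(W_r\cap\mathrm{pr}_1^{-1}O';\mathcal P_s)\quad(r\ge1).$$
For $r\ge1$, the map $\pi\colon X_r\to\Gamma_c(O';\mathcal P_1)$ is a quasi-isomorphism, by Lemma 2.4 and the Thom isomorphism.

For a non-decreasing unbounded function $\nu\colon\mathbb N\to\mathbb N$, let $T(O',\nu)$ be the complex of sequences with $x_i\in X_{\nu(i)}[t,dt]$. It is the homotopy limit of the tower $(X_{\nu(i)})_i$. Almost all maps in this tower are quasi-isomorphisms. By the Milnor sequence, $T(O',\nu)$ thus has the cohomology of $X_r$ for $r\geq1$.

It follows that $\pi$ is a quasi-isomorphism from $T(O',\nu)$ to its analog for $s=1$. So is the inclusion of $\Gamma_c(O';\mathcal P_1)$ into the latter. Finally, $\mathrm{Loc}_O(s)$ is the filtered union of the $T(O',\nu)$, which proves the claim. ∎

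### 4.2 The local Frobenius structure

Let $u_s\in H^{d(s-1)}(\mathrm{Loc}(s))\cong\mathbb Q$ be the class with $\pi(u_s)=1$. By the preceding proof, $\mathrm{ev}(u_s)$ is the image of the Thom class of $W_r$. Thus $\mathrm{ev}(u_s)=\Delta_!(1)$.

Evaluation followed by restriction to a fiber is a map of $d$-cyclic operads $H(\mathrm{Loc})\to\mathrm{End}_{H^*(M)}$. It sends $u_s$ to $\delta_s$, so it is injective in degree $d(s-1)$. Therefore $\delta_s\mapsto u_s$ defines a map $\mathrm{Com}_d\to H(\mathrm{Loc})$.

**Definition 4.3.** A *local structure* is a map $m\colon\mathcal C_d\to\mathrm{Loc}$ that induces $\delta_s\mapsto u_s$. We put $m_0=\mathrm{ev}\circ m\colon\mathcal C_d\to\mathrm{End}_A$.

A local structure exists by Lemmas 2.6 and 4.2. It gives $A$ a second $C_\infty$-structure, which we now compare with the product of $A$.

**Lemma 4.4.** *There is a quasi-isomorphism of $C_\infty$-algebras $g\colon(A,m_0)\to(A,\cdot)$ with $g_1\circ g_1\simeq g_1$.*

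*Proof.* Regard the elements of $\overline{\mathrm{Loc}}(r+1)$ as operations with $r$ inputs. They can be composed. They can also be multiplied, by multiplying their output slots; this preserves the support condition by Lemma 2.4. The product is associative, commutative, and compatible with composition in the inputs. Under $\mathrm{ev}$ and contraction, it becomes the pointwise product of multilinear maps to $A$.

It thus suffices to solve the equations for a $C_\infty$-map inside $\overline{\mathrm{Loc}}$. We need elements $g_r\in\overline{\mathrm{Loc}}(r+1)$ of degree $1-r$ that vanish on shuffles and satisfy
$$\partial g_r=\sum_{a+c=r}\pm\,g_a\cdot g_c+\sum_{\substack{a+c=r+1\\c\ge2}}\sum_i\pm\,g_a\circ_im_c .$$
Here $m_c$ is the operation of $m$ with $c$ inputs. As usual, the equations of lower arity imply that the right-hand side is a cocycle that vanishes on shuffles. The shuffle condition defines a direct summand of the complex, so we need only show that this cocycle is exact.

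Let $g_1$ represent $u_2$. For $r=2$ the obstruction is $\pm(g_1\cdot g_1-g_1\circ m_2)$. Its image under $\pi$ is $\pm(1-1)=0$ in cohomology, so it is exact by Lemma 4.2. For $r\ge3$ the obstruction has degree $2-r<0$, so it is exact by the same lemma.

On the cohomology of each fiber, $g_1$ is contraction with $\delta_2$, which is the identity. So $g$ is a quasi-isomorphism. Finally, $g_1\circ g_1$ and $g_1$ both have image $1$ under $\pi$, so they are cohomologous. ∎

### 4.3 Comparison with Frobenius models

**Proposition 4.5.** *Let $R$ be a finite $k$-module with a perfect pairing $b_R$. Let $f_1\colon R\to A$ be a quasi-isomorphism such that $b_R-f_1^*b=\partial\beta$ for a symmetric form $\beta$. Then there is a Frobenius structure $\mu'$ on $(R,b_R)$ such that:*

1. *$f_1^{\otimes s}\mu'(\gamma)$ is cohomologous to $m_0(\gamma)$ for every cocycle $\gamma\in\mathrm{GC}^d(n,s)$;*
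2. *there is a map of $C_\infty$-algebras $f'\colon(R,\mu')\to(A,\cdot)$ with $f_1'\simeq f_1$.*

*Proof.* We first make $f_1$ isometric. Let $K$ be the cone of $\mathrm{id}_R$. Extend $\beta$ by zero from $R\subseteq K$ to $K$, and give $K$ the coboundary of this extension as its pairing. Let $A'=A\oplus K$ be the orthogonal sum. Then $i=(f_1,\mathrm{incl})\colon R\to A'$ and the inclusion $A\to A'$ are isometric quasi-isomorphisms. They induce quasi-isomorphisms of $d$-modular operads
$$\mathrm{End}_R\xrightarrow{\ i_*\ }\mathrm{End}_{A'}\longleftarrow\mathrm{End}_A.$$
By cofibrancy, there is a map $\mu'\colon\mathcal C_d\to\mathrm{End}_R$ such that $i_*\mu'$ is homotopic to $m_0$ in $\mathrm{End}_{A'}$. Evaluating on $\gamma$ and projecting from $A'$ to $A$ proves (1).

For (2), let $f'$ be the composite
$$(R,\mu')\xrightarrow{\ i\ }(A',i_*\mu')\longrightarrow(A',m_0)\xrightarrow{\ \mathrm{pr}\ }(A,m_0)\xrightarrow{\ g\ }(A,\cdot).$$
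The first arrow is a strict map because $i$ is isometric. The second is the isotopy of Lemma 3.1(2). The third is a strict map because $K$ is orthogonal to $A$.

The linear part of $f'$ is $g_1f_1$. By Lemma 4.4 we have $g_1(g_1f_1-f_1)\simeq0$. Composition with $g_1$ is a quasi-isomorphism of $\operatorname{Hom}(R,A)$, so $g_1f_1\simeq f_1$. ∎

**Theorem 4.6.** *Every manifold bundle has a Frobenius model. For every Frobenius model, every local structure $m$, and every $\gamma\in H(\mathrm{GC}^d(n,s))$, we have*
$$Z(\gamma)=[m_0(\gamma)]\in H^*(E^s).$$
*In particular, $Z(\gamma)$ is independent of the model and natural under pullback of bundles.*

*Proof.* Let $(R,b_R,\mu,f)$ be a Frobenius model. By Lemma 3.5 we can apply Proposition 4.5, which gives $\mu'$ and $f'$. By Lemma 3.1(1), the identity of $R$ extends to an isotopy from $\mu'$ to $\mu$. So $\mu(\gamma)$ and $\mu'(\gamma)$ are cohomologous by Proposition 3.3, and the formula follows from Proposition 4.5(1).

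For existence, Proposition 4.5(2) shows that it suffices to find a finite $R$ and a quasi-isomorphism $f_1\colon R\to A$ with $f_1^*b$ perfect. This is the usual twisted tensor product. Let $\mathcal H$ be the local system given by the cohomology of the fibers. We construct a differential $D$ on $R=k\otimes\mathcal H$ and the map $f_1$ in the form
$$D=\partial_k+\sum_{i\ge2}D_i,\qquad f_1=\sum_{i\ge0}\varphi_i,$$
with $D_i\in\Gamma(k^i\otimes\mathcal H^\vee\otimes\mathcal H)$ and $\varphi_i\in\Gamma(k^i\otimes\mathcal H^\vee\otimes V)$.

The functors $\Gamma(k^i\otimes\mathcal H^\vee\otimes-)$ are exact. So we can choose $\varphi_0$ to lift the identity of $\mathcal H$ to the cocycles of $V$. Suppose inductively that the error $\eta=\partial_Af_1-f_1D$ starts in $k$-degree $i$. The identity $\partial_A\eta+\eta D=-f_1D^2$ shows that $D^2$ vanishes in $k$-degrees below $i$ and that $\partial_V\eta_i=-\varphi_0(D^2)_i$. Passing to the cohomology of $V$ gives $(D^2)_i=0$, so $\eta_i$ is $\partial_V$-closed. Let $D_i$ be its class, which is zero for $i=1$, and choose $\varphi_i$ to cancel the remaining exact term. The process ends for degree reasons.

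The $D_i$ lower the degree in $\mathcal H$, so $R$ is finite. Filtering by $k$-degree shows that $f_1$ is a quasi-isomorphism. The pairing $f_1^*b$ is the Poincaré pairing plus nilpotent terms of positive $k$-degree, so it is perfect. ∎

## 5 Vanishing of graph classes

In this section we prove Theorem A. We begin with sphere bundles, and then reduce the general case to them.

### 5.1 Sphere bundles

**Lemma 5.1.** *Let $S\to B$ be a manifold bundle with fiber $S^d$ that has a section. Then $Z(\gamma)=0$ for every $\gamma$ of positive excess.*

*Proof.* The Gysin image of $1$ under the section is represented by a cocycle $x\in\Gamma A$ of degree $d$. It restricts to the orientation class of each fiber.

If $d$ is odd, let $R$ be the exterior algebra on $x$ over $k$. Then $R\to A$ is a quasi-isomorphism of cdgas.

If $d$ is even, the Leray–Hirsch theorem gives $[x]^2=a[x]+a'$ with $a,a'\in H^*(B)$. After subtracting a representative of $a/2$ from $x$, we may assume that $x^2-c$ is exact for some cocycle $c\in\Gamma k$. Let $N$ be the free cdga over $k$ on $x$ and $y$, with $\partial y=x^2-c$. It maps quasi-isomorphically both to $A$ and to $R=k[x]/(x^2-c)$. Lemma 3.1(1) then gives a quasi-isomorphism of $C_\infty$-algebras $R\to N\to A$.

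In both cases, pair two elements of $R$ by taking the coefficient of $x$ in their product. This makes $R$ a Frobenius model with $\mu_r=0$ for all $r\ge3$. A graph of positive excess has a vertex of valence at least four, so it evaluates to zero. ∎

### 5.2 Graphs with hairs

For $\gamma\in H(\mathrm{GC}^d(n,s))$ with $s\ge1$, put
$$\varepsilon_E(\gamma)=(\mathrm{pr}_1)_!Z(\gamma)\in H^*(E).$$
By Theorem 4.6 and Lemma 4.2, this class corresponds to $[m(\gamma)]\in H(\mathrm{Loc}(s))$. In particular, $\varepsilon_E(\gamma)=0$ implies $Z(\gamma)=0$.

**Proposition 5.2.** *Let $E$ and $E'$ be manifold bundles over $B$. Suppose that they contain a common open subset $U$ over $B$, on which their orientations agree. Then $\varepsilon_E(\gamma)$ and $\varepsilon_{E'}(\gamma)$ have the same restriction to every compact subset $C\subseteq U$.*

*Proof.* The complex $V_U=(p|_U)_!\Omega_U$ of forms with proper support is a subcomplex of both $V=p_*\Omega_E$ and $V'=p'_*\Omega_{E'}$. The two integrals restrict to chain homotopic maps $V_U\to k$, since both represent fiber integration over $U$. The terms of $k$ are injective, so the homotopy extends to $V'$. After changing the integral of $E'$ by this homotopy, the two integrals agree on $V_U$. This change does not affect the graph classes, since Definition 3.4 and the classes $Z(\gamma)$ do not involve the integral.

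Let $\mathrm{Loc}^U(s)$ consist of the sequences of compactly supported sections over $U^s$ whose supports converge to $\Delta(K)$ for some compact $K\subseteq U$. This $d$-modular operad depends only on $U$ and on the integral on $V_U$. So it is the same for $E$ and $E'$.

Choose $\chi\in P(s)^0$ with compact support in $U^s$ and equal to $1$ near $\Delta(C)$. For $x\in\mathrm{Loc}(s)$ we have $\chi x\in\mathrm{Loc}^U(s)$ and $x-\chi x\in\mathrm{Loc}_{E\setminus C}(s)$. Hence $\mathrm{Loc}^U\to\mathrm{Loc}|_C$ is surjective. Its kernel consists of the sequences for which $K$ can be chosen in $U\setminus C$. So the operads of germs along $C$ for $E$ and for $E'$ are one and the same operad $Q$. This identification preserves $1\in Q(1)$, and hence also $\pi$ and the isomorphisms of Lemma 4.2.

Local structures for $E$ and $E'$ now give two maps $\mathcal C_d\to Q$. Both send $\delta_s$ to the unique cohomology class whose image under $\pi$ is $1$. By Lemmas 4.2 and 2.6 they are homotopic, so they agree on $\gamma$ in $H(Q(s))$. Under Lemma 4.2, their values on $\gamma$ are the two restrictions in the statement. ∎

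**Proposition 5.3.** *If $\gamma\in H(\mathrm{GC}^d(n,s))$ has positive excess and $s\ge1$, then $Z(\gamma)=0$ for every manifold bundle.*

*Proof.* First suppose that $p$ has a section $\sigma$. By Proposition 2.2, $\sigma(B)$ has an open neighborhood $U$ that is an $\mathbb R^d$-bundle over $B$. Its fiberwise one-point compactification $S$ is an $S^d$-bundle with a section, and we orient it compatibly with $U$. Proposition 5.2 and Lemma 5.1 give
$$\sigma^*\varepsilon_E(\gamma)=\sigma^*\varepsilon_S(\gamma)=0.$$

In general, let $\psi\colon X\to E$ be any map from a connected finite complex. The pullback of $E$ along $p\psi$ has a tautological section. By naturality and the first case, $\psi^*\varepsilon_E(\gamma)=0$. Such maps detect rational cohomology. So $\varepsilon_E(\gamma)=0$, and hence $Z(\gamma)=0$. ∎

### 5.3 The general case

**Theorem 5.4.** *Let $p\colon E\to B$ be a manifold bundle and $\gamma\in H(\mathrm{GC}^d(n,s))$.*

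1. *If $\gamma$ has positive excess, then $Z(\gamma)=0$ in $H^*(E^s)$.*
2. *If $\gamma$ is the class of a trivalent graph, then $Z(\gamma)=\pm\Delta_!(e^n)$. For $s=0$, read $\Delta=p$.*

*Proof.* (1) By Proposition 5.3, only the case $s=0$ remains, and then $n\ge2$. We relate such graphs to graphs with one hair.

For a $d$-cyclic operad $Q$, regard $r\mapsto Q(r+1)$ as a $Q$-module, with the extra slot never glued. Gluing $1$ into the extra slot defines a map of modules $\rho\colon\mathrm{Loc}(r+1)\to\mathrm{Loc}(r)$. It likewise defines an isomorphism of modules $\rho\colon\mathrm{Com}_d(r+1)\to\mathrm{Com}_d(r)$. Both have degree $-d$.

The number $2-r$ is additive under gluing. So $x\mapsto(2-r)\rho^{-1}[x]$ is a closed derivation $\mathcal C_d(r)\to\mathrm{Com}_d(r+1)$. The map $\mathcal C_d\to\mathrm{Com}_d$ is a surjective quasi-isomorphism. By induction on the arity of the generators, the derivation therefore lifts to a closed derivation
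$$T\colon\mathcal C_d(r)\longrightarrow\mathcal C_d(r+1),$$
which preserves the excess.

Now $\rho\circ m\circ T$ and $(2-r)\,m$ are closed derivations $\mathcal C_d\to\mathrm{Loc}$ along $m$ of degree $0$, and they agree on cohomology. By Lemma 2.6(2), they differ by the boundary of a derivation.

All these derivations extend to graphs by summing over the vertices. In particular, $T$ gives a chain map $\mathrm{GC}^d(n,0)\to\mathrm{GC}^d(n,1)$ that preserves the excess. For a graph without hairs we have $\sum_v(2-\operatorname{val}(v))=2-2n$. Using Theorem 4.6, we conclude that
$$(2-2n)\,Z(\gamma)=\pm\,p_!Z(T\gamma).$$
The right-hand side vanishes by Proposition 5.3. Since $n\geq2$, this proves (1).

(2) By Theorem 4.6, $Z(\gamma)$ is obtained by gluing copies of $\Delta_!(1)\in H^*(E^3)$ according to the graph. Gluing along a spanning tree gives $\pm\Delta_!(1)\in H^*(E^{s+2n})$. Each of the remaining $n$ edges restricts a class $\Delta_!(a)$ to a partial diagonal and then integrates over the repeated coordinate. The restriction is $\pm\Delta_!(ae)$ by the definition of $e$, and integration preserves this form by functoriality of Gysin maps. ∎

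Theorem A follows by multiplying with $x_1\times\dots\times x_s$ and integrating over the fibers.

## 6 Applications

We now deduce Corollary B, using the notation of §1.2. A $W_{g,1}$-bundle that is trivialized along the boundary can be closed up with a disk. Labeling hairs by the vertical rational Pontryagin classes of the closed bundle defines
$$\kappa\colon\Lambda\longrightarrow H^*(\mathrm{BHomeo}_\partial(W_{g,1}))\longrightarrow H^*(\mathrm{BDiff}_\partial(W_{g,1})).$$
The formulas of Theorem A show that these maps are compatible with increasing $g$.

We use the following theorem of Galatius–Randal-Williams [GRW]. For $2m\ge6$, the ring $\lim_gH^*(\mathrm{BDiff}_\partial(W_{g,1}))$ is polynomial on the classes $\kappa_c=p_!(c)$. Here $c$ runs through the monomials of degree greater than $2m$ in $e$ and the $p_i$ with $m/4<i<m$.

**Corollary 6.1.** *The kernel of $\Lambda\to\lim_gH^*(\mathrm{BDiff}_\partial(W_{g,1}))$ is the ideal $I$ generated by the elements listed in Corollary B.*

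*Let $\Lambda'\subseteq\Lambda$ be the subalgebra generated by the graph classes whose labels $p_i$ all satisfy $i<m$; this includes all classes without hairs. On $\Lambda'$, the stable kernel is generated by the classes of positive excess, both for diffeomorphisms and for homeomorphisms.*

*Proof.* For even $d$, the part of $H(\mathrm{GC}^d(n,s))$ of excess zero is spanned by any one trivalent graph, and $\Sigma_s$ acts trivially on it. By Theorem A, $\kappa$ kills the generators of positive excess. It sends $\langle n;i_1,\dots,i_s\rangle$ to $\kappa_{e^np_{i_1}\cdots p_{i_s}}$, with no sign since $d$ is even.

An oriented vector bundle of rank $2m$ has $p_m=e^2$ and $p_i=0$ for $i>m$. So $I$ lies in the kernel. The quotient $\Lambda/I$ is generated by the classes $\langle n;i_1,\dots,i_s\rangle$ with $m/4<i_r<m$. These map to distinct polynomial generators in the theorem of [GRW]. Hence the kernel equals $I$.

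The same argument proves the statement about $\Lambda'$ for diffeomorphisms. The kernel for homeomorphisms is contained in the kernel for diffeomorphisms, and it contains the classes of positive excess by Theorem A. ∎

## References

[Ber] A. Berglund, forthcoming work on Poincaré duality fibrations and graph complexes, as described in [NS].

[BM] A. Berglund and I. Madsen, *Rational homotopy theory of automorphisms of manifolds*, Acta Math. 224 (2020).

[Bia] A. Bianchi, *String topology and graph cobordisms*, arXiv:2511.14978.

[BV] M. Borinsky and K. Vogtmann, *The Euler characteristic of the moduli space of graphs*, Adv. Math. 432 (2023).

[Bre] G. Bredon, *Sheaf theory*, 2nd ed., Springer, 1997.

[CMW] R. Campos, S. Merkulov and T. Willwacher, *The Frobenius properad is Koszul*, Duke Math. J. 165 (2016).

[CKV] J. Conant, M. Kassabov and K. Vogtmann, *Hairy graphs and the unstable homology of Mod(g,s), Out(Fₙ) and Aut(Fₙ)*, J. Topol. 6 (2013).

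[DR] V. Dolgushev and C. Rogers, *A version of the Goldman–Millson theorem for filtered $L_\infty$-algebras*, J. Algebra 430 (2015).

[DWW] W. Dwyer, M. Weiss and B. Williams, *A parametrized index theorem for the algebraic K-theory Euler class*, Acta Math. 190 (2003).

[GRW] S. Galatius and O. Randal-Williams, *Stable moduli spaces of high-dimensional manifolds*, Acta Math. 212 (2014).

[GK] E. Getzler and M. Kapranov, *Modular operads*, Compositio Math. 110 (1998).

[GVW] M. Grego, T. Vítek and T. Willwacher, *The homology of Out(F₈) and Aut(F₇)*, arXiv:2609.30872.

[HL1] A. Hamilton and A. Lazarev, *Symplectic $C_\infty$-algebras*, arXiv:0707.3951.

[HL2] A. Hamilton and A. Lazarev, *Characteristic classes of $A_\infty$-algebras*, arXiv:0801.0904.

[Hol] P. Holm, *The microbundle representation theorem*, Acta Math. 117 (1967).

[JF] T. Johnson-Freyd, *Tree- versus graph-level quasilocal Poincaré duality on $S^1$*, arXiv:1412.4664.

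[KS] M. Kashiwara and P. Schapira, *Sheaves on manifolds*, Springer, 1990.

[Kis] J. Kister, *Microbundles are fibre bundles*, Ann. of Math. 80 (1964).

[Kon] M. Kontsevich, *Feynman diagrams and low-dimensional topology*, First European Congress of Mathematics, Vol. II, Birkhäuser, 1994.

[LV] J.-L. Loday and B. Vallette, *Algebraic operads*, Springer, 2012.

[Mat] T. Matsuyuki, *Double graph complex and characteristic classes of fibrations*, Pacific J. Math. 301 (2019).

[NS] F. Naef and R. Stoll, *A rational model for the fiberwise THH transfer II: $A_\infty$-algebras*, arXiv:2604.24709.

[NW] F. Naef and T. Willwacher, *Homotopy Frobenius structures on the cohomology of a manifold*, arXiv:2606.28466.

[TZ] T. Tradler and M. Zeinalian, *Infinity structure of Poincaré duality spaces*, with an appendix by D. Sullivan, Algebr. Geom. Topol. 7 (2007).
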